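# Averaging Through the Singular Leaves of an Integrable System: A Kirchhoff Limit on the Open Book

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Freidlin–Wentzell averaging principle, globally in phase space, for completely integrable Hamiltonian systems with any number of degrees of freedom. The system is real analytic with nondegenerate singularities, almost all of its tori are nonresonant, and the perturbation is an arbitrary smooth elliptic diffusion operator. No product structure is assumed.

The slow motion converges to a strong Markov diffusion on the open book formed by the connected level sets of the first integrals. This diffusion is the unique solution of the martingale problem given by the averaged operator on the pages and a weighted Kirchhoff condition on the binding. The corners of the book are not visited at positive times and carry no gluing condition.

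Convergence holds from every deterministic starting point outside the corners. It holds from the corners too if the system has two degrees of freedom or satisfies the non-splitting condition. For volume-preserving flows that are ergodic on almost every connected level set, we also prove convergence from every regular level set, with no assumption on the singularities.

## 1. Introduction

Under a small random perturbation, the first integrals of a conservative system move slowly. On their time scale the perturbed process $X^\varepsilon$ has generator

$$L_\varepsilon=\varepsilon^{-1}v+L,$$

where $v$ is the unperturbed vector field and $L$ is a diffusion operator. For the flow of a Morse Hamiltonian in the plane, Freidlin and Wentzell [8] proved that the slow motion converges to a diffusion on the graph of connected level sets, with Kirchhoff conditions at the saddles.

With several first integrals $F=(F_1,\dots,F_n)$, the graph becomes an open book. Its points are the connected components of the level sets of $F$, called leaves. Regular leaves fill $n$-dimensional pages, and the pages meet along a binding made of separatrices. One expects the limit to be a diffusion governed by an averaged operator on the pages and gluing conditions on the binding. Freidlin and Wentzell discuss this picture in [12, Chapter 9], together with the obstacle to proving it: the limit cannot be identified without a regularity theory for elliptic equations on the book.

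Marconi [18], whose paper is our starting point, recalls this problem. He develops the regularity theory for smooth Riemannian pages glued along one smooth binding, and obtains the resulting Kirchhoff diffusion as a limit of switching processes. The books produced by averaging are much more singular. The period of the fast motion diverges at the binding, so the averaged operator loses ellipticity there. Bindings cross each other and run into the boundary of the book. Focus-focus singularities create further strata of codimension two.

Earlier averaging theorems with several first integrals are of three kinds. The first kind works in action–angle or Birkhoff coordinates, and so stays away from separatrices [9, 13, 16, 17]. The second allows separatrices in product situations. In [10] the book is the product of a graph and a Euclidean space, and in [11] planar oscillators are coupled through the drift.

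The third kind is variational. It rests on the fact that a large incompressible drift restricts the Dirichlet form to the $H^1$ first integrals [3, 4]. Barret and von Renesse [2] brought this idea to averaging. Barret and Raimond [1] corrected and extended their argument to a general convergence theorem. Applying it requires the regularity of the limiting form, which they establish for planar Hamiltonian flows and for one three-dimensional example. Franke and Sheu [7] construct a limit on an abstract state space. To our knowledge, the limit has not been identified for any general class of systems with several first integrals and separatrices.

We identify it for completely integrable systems with nondegenerate singularities, which are the higher-dimensional counterpart of Morse Hamiltonians. Our main theorem (Theorem 6.3) says that the slow motion converges in path space to a strong Markov diffusion. On the pages its generator is the leafwise average of $L$. At a binding with equation $h=0$ it satisfies

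$$\sum_i\gamma_i\,\partial_{\nu_i}u_i=0,\qquad \gamma_i=\int_{S_i}|\nabla h|^2\,d\ell .$$

Here $\partial_{\nu_i}$ is the derivative in $|h|$ on page $i$, $S_i$ is the part of the separatrix bordering that page, $\ell$ is the invariant measure on level sets, and the gradient is taken in the metric defined by $L$. These data determine the limit uniquely. After time zero it stays in the union of the pages and the binding.

The theorem covers every starting point when $n\le2$, and in any dimension under the standard non-splitting condition. In the remaining cases we exclude certain starting leaves, which lie over a set of codimension at least two.

The proof works with first integrals on the phase space, where all coefficients are smooth. Its central step is the continuity of weak solutions at singular leaves. Near such a leaf we use boxes of size $r$ in the regular directions, $r^2$ in the elliptic directions, and $r/\sqrt{\log(1/r)}$ in the hyperbolic and focus-focus directions. On these boxes first integrals satisfy a scale-invariant Sobolev–Poincaré inequality, and Moser's method applies. An occupation estimate uniform in $\varepsilon$ then turns convergence in $L^p$ into convergence from single starting points.

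Section 2 describes the leaf space. Section 3 studies the averaged equation at the binding and at the corners, and Section 4 proves continuity. Section 5 gives the estimates for the perturbed processes, and Section 6 proves the limit theorems.

Degenerate singularities, such as parabolic orbits, are treated only in part. Theorem 6.2 gives convergence in their presence and characterizes the limit by its resolvent, but we do not derive gluing conditions at them.

### 1.1. Notation

- Subsets of the leaf space, and functions on it, are identified with their lifts to the phase space. A function is *invariant* if it is almost everywhere equal to a Borel function of the leaf.
- $\operatorname{osc}$ denotes the essential oscillation, and $a\asymp a'$ means $C^{-1}a\le a'\le Ca$.
- Constants $C$ may change between occurrences and never depend on $\varepsilon$.

## 2. The leaf-space geometry

### 2.1. Leaves and the quotient space

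Let $M$ be a connected manifold without boundary, of dimension $N\ge2$, with a smooth positive measure $\mu$. Let $v$ be a smooth vector field preserving $\mu$, and let $F:M\to\mathbb R^n$ be a smooth proper map with $vF=0$. Let $L$ be a smooth elliptic diffusion operator. Its symbol defines a Riemannian metric, in which

$$L=\tfrac12\operatorname{div}_\mu\nabla+b$$

for a smooth vector field $b$.

A *leaf* is a connected component of a level set of $F$. Let $\mathcal B$ be the space of leaves with the quotient topology, and $\pi:M\to\mathcal B$ the projection. The slow motion is $Z^\varepsilon=\pi(X^\varepsilon)$.

A leaf is *regular* if it contains no critical point of $F$. By Ehresmann's theorem the regular leaves form an open set $\mathcal B_{\rm reg}$, which is a manifold with local coordinates $F$. There $d\mu=d\ell\,dF$ for smooth measures $\ell$ on the leaves. We write $[g]=\int g\,d\ell$ for the integral over a leaf.

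**Assumption 2.1.**

(a) $dF$ has rank $n$ almost everywhere.

(b) On almost every regular leaf, the flow of $v$ is ergodic for $\ell$.

(c) There are $\alpha_0>0$ and a smooth proper invariant function $\Psi:M\to[1,\infty)$ with $L\Psi\le\alpha_0\Psi$.

This assumption is in force throughout. Condition (c) prevents explosion and is automatic for compact $M$. By (a) and Sard's theorem, $\mathcal B_{\rm reg}$ has full measure. On it the averaged operator is $\bar Lu=[Lu]/[1]$. Integration against test functions gives, in any coordinates on the target of $F$,

$$[1]\,\bar Lu=\tfrac12\sum_{i,j}\partial_i(A^{ij}\partial_ju)+\sum_j[bF_j]\,\partial_ju,\qquad A^{ij}=[\langle\nabla F_i,\nabla F_j\rangle].\tag{2.1}$$

Thus $\bar L$ is smooth and elliptic on $\mathcal B_{\rm reg}$.

For a leaf $\Lambda$, let $U_\delta(\Lambda)$ be the component of $\{|F-F(\Lambda)|<\delta\}$ containing $\Lambda$. Let $\mathcal G$ be the algebra of smooth invariant functions with compact support.

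**Lemma 2.2.** *The sets $U_\delta(\Lambda)$ form a base of neighborhoods of $\Lambda$. The space $\mathcal B$ is locally compact, separable and metrizable, and $\pi$ is proper. The algebra $\mathcal G$ contains cutoffs and partitions of unity, and is dense in $C_0(\mathcal B)$.*

*Fix a metric on $\mathcal B$. For every compact $K\subset M$ and every $\gamma>0$ there is $\delta>0$ such that each connected $S\subset K$ with $\operatorname{diam}F(S)<\delta$ has $\operatorname{diam}\pi(S)<\gamma$.*

*Proof.* The sets $U_\delta(\Lambda)$ are open unions of leaves. Their closures are nested continua, whose intersection is a connected subset of a level set and hence equals $\Lambda$. This proves the first claim. It follows that $\mathcal B$ is Hausdorff and that $\pi$ is closed with compact fibers, which gives the second.

The functions $\mathbf 1_{U_\delta(\Lambda)}\psi(F)$, with $\psi$ smooth and supported in the ball of radius $\delta$ about $F(\Lambda)$, belong to $\mathcal G$. With the Stone–Weierstrass theorem this gives the third claim.

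If the last claim failed, there would be connected sets $S_i\ni x_i\to x$ with $\operatorname{diam}F(S_i)\to0$ and $\operatorname{diam}\pi(S_i)\ge\gamma$. But such sets eventually lie in every $U_\delta(\pi(x))$. ∎

### 2.2. Normal charts

In the rest of this section $M$ is symplectic, $N=2n$, and the components of $F$ Poisson commute. The main example is $v=X_H$ for a Hamiltonian $H$ commuting with $F$, with $\mu$ the Liouville measure. Condition (b) then says that the frequencies are rationally independent on almost every Liouville torus.

The Hamiltonian flows of $F_1,\dots,F_n$ define an action of $\mathbb R^n$ preserving every leaf. *Orbit* will always refer to this action. The dimension of an orbit is the rank of $dF$ on it.

A *normal chart* at $p\in M$ consists of coordinates $(z,\theta,\xi,\zeta)$ centered at $p$ and coordinates $(z,h,e)$ centered at $F(p)$ in which

$$F=(z,h,e),\qquad h_j=x_jy_j\quad(1\le j\le k),\qquad e_i=|\zeta_i|^2\quad(1\le i\le l).\tag{2.2}$$

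Here $z,\theta\in\mathbb R^d$ and $\zeta\in\mathbb C^l$, and $\xi_j=(x_j,y_j)\in\mathbb K_j^2$ with $\mathbb K_j=\mathbb R$ (a hyperbolic block) or $\mathbb K_j=\mathbb C$ (a focus-focus block). After rescaling, the chart is defined near the closure of the set $P$ on which every scalar coordinate has modulus less than one. We call $P$ itself the chart.

A leaf is *nondegenerate* if each of its points has a normal chart. For real-analytic systems this is the usual notion of nondegeneracy, by Vey's theorem [21]; see [15, Section 1.2] for the statement in arbitrary rank.

An *arm* $\kappa$ of $P$ is a choice of one of the four conditions $\pm x_j>0$, $\pm y_j>0$ in each real block, and of one of the conditions $x_j\ne0$, $y_j\ne0$ in each complex block. It defines an open set $P_\kappa\subset P$, and these sets cover $P$ up to a null set. Call the nonvanishing variable $x_j$. Then $(z,h,\zeta,\theta,x)$ are coordinates on $P_\kappa$, with $|h_j|<|x_j|<1$ and

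$$d\mu\asymp dz\,dh\,d\zeta\,d\theta\prod_j|x_j|^{-\dim\mathbb K_j}dx_j .$$

For $0<|h_j|<1/2$, integration over the range of $x_j$ gives

$$\int\frac{dx_j}{|x_j|^{\dim\mathbb K_j}}\asymp\log\frac1{|h_j|},\qquad\int\frac{|x_j|^2\,dx_j}{|x_j|^{\dim\mathbb K_j}}\asymp\int\frac{|\xi_j|^2\,dx_j}{|x_j|^{\dim\mathbb K_j}}\asymp1.\tag{2.3}$$

The level sets of $(z,h,\zeta)$ in $P_\kappa$ are connected. Hence an invariant function $w$ has the form $w_\kappa(z,h,\zeta)$ on $P_\kappa$. If $w\in H^1_{\rm loc}$, then $w_\kappa\in H^1_{\rm loc}$, including across the sets $h_j=0$.

Two arms are *adjacent* if they intersect and differ in one block $j$ only. Then $w_\kappa=w_{\kappa'}$ on one of the half-spaces $\pm h_j>0$ if the block is real, and almost everywhere if it is complex. Any two arms of $P$ are joined by a chain of adjacent arms.

**Lemma 2.3.** *Let $\Lambda$ be a nondegenerate leaf, and choose a normal chart at a point of each closed orbit in $\Lambda$. Then finitely many images $P_1,\dots,P_J$ of these charts under the action cover some $U_\delta(\Lambda)$. They are normal charts, with the following properties.*

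*(i) Say that two charts overlap if some point of $\Lambda$ lies in an arm of each. Any two of the charts are joined by a chain of overlapping charts.*

*(ii) The number $l$ and the germs at $F(\Lambda)$ of $\{e\ge0\}$ and $\{e=0\}$ are the same for all the charts.*

*Proof.* In a normal chart at $p\in\Lambda$, the points of $\Lambda$ of rank at most $d$ form the disc $\{z=0,\ \xi=0,\ \zeta=0\}$. Near $p$ this disc lies in the orbit of $p$. So any other orbit with $p$ in its closure has larger dimension. Therefore an orbit of least dimension in an orbit closure is closed.

It follows that every point of $\Lambda$ is carried by the action into one of the chosen charts. The action preserves $F$, so it maps normal charts to normal charts. Compactness gives the finite cover.

The points lying in an arm are open and dense in $P_j\cap\Lambda$, and $\Lambda$ is connected. This proves (i).

By (2.2), $F$ maps small neighborhoods of any point of $P_j\cap\Lambda$ onto relative neighborhoods of $0$ in $\{e\ge0\}$. Hence overlapping charts have the same germ $\{e\ge0\}$. This germ is a manifold with corners whose smallest stratum is $\{e=0\}$, which proves (ii). ∎

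A nondegenerate leaf is *balanced* if the number $k$ and the subspace $\operatorname{Im}dF\subset\mathbb R^n$ are the same on all its closed orbits. Let $\mathcal B_*$ be the set of balanced leaves, enlarged to the set of all nondegenerate leaves when $n=2$.

Leaves with only one closed orbit are balanced, and so are all nondegenerate leaves when $n=1$. So are the leaves satisfying Zung's non-splitting condition [22], which requires all closed orbits of the leaf to have the same local bifurcation diagram. Indeed, these orbits then have the same Williamson type [15, Section 1.3], and $\operatorname{Im}dF$ is the tangent space to the smallest stratum of the diagram.

**Assumption 2.4.** The system is completely integrable as above, and every leaf is nondegenerate. There is a countable partition of $\mathbb R^n$ into embedded submanifolds, called strata, such that for every normal chart at a point $p$, the stratum through $F(p)$ lies in $\{h=0,\ e=0\}$ near $F(p)$.

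**Lemma 2.5.** *Assumption 2.4 holds for every real-analytic integrable system whose singular points are nondegenerate.*

*Proof.* Cover $M$ by a locally finite family of analytic normal charts. For a chart $P$ and a set $I$ of its blocks, elliptic ones included, let $C_I\subset\bar P$ be the set where these blocks vanish. Since $F$ is proper, the compact subanalytic sets $F(C_I)$ form a locally finite family. Hence $\mathbb R^n$ has a locally finite stratification in which each of them is a union of strata [5].

Let $p\in P$, and let $I$ be the set of blocks vanishing at $p$. The stratum through $F(p)$ lies in $F(C_I)$, and so in the subspace where the coordinates $h_j,e_i$ of the blocks in $I$ vanish. Near $F(p)$ this subspace is the image of the points near $p$ that have the same rank as $p$. That image is the set $\{h=0,\ e=0\}$ of any normal chart at $p$. ∎

### 2.3. Pages, binding and corners

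A singular nondegenerate leaf $\Lambda$ is a *binding leaf* if the normal charts at its singular points consist of a single hyperbolic block and all define the same germ $\{h=0\}$. Such a leaf is balanced, because a closed regular orbit would be the whole leaf. Let $\Gamma$ be the set of binding leaves. By (2.2), $\mathcal B_{\rm reg}\cup\Gamma$ is open. Put

$$\mathcal N=\mathcal B\setminus(\mathcal B_{\rm reg}\cup\Gamma).$$

Under Assumption 2.4, leaves over open strata are regular. A singular leaf over a stratum of codimension one is a binding leaf if $l=0$, and a single elliptic orbit if $l=1$. Thus $\mathcal N$ consists of these elliptic leaves and of *corners*, which lie over strata of codimension at least two. Only corners can lie outside $\mathcal B_*$.

Fix a binding leaf, and take target coordinates $(z,h)$ from one of its charts. In any other chart at a singular point, $h=ah'$ with $a$ smooth and nonzero. Replacing $x'$ by $ax'$ and $z'$ by $z$, we may assume that all charts in Lemma 2.3 use the same $(z,h)$.

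Patch the coordinate fields $\partial_{z_a}$ of these charts with a partition of unity. This gives smooth vector fields $Y_a$ near the leaf with

$$Y_az_{a'}=\delta_{aa'},\qquad Y_ah=0.$$

Their flows map leaves to leaves.

Let $U$ be the part of $U_\delta(\Lambda)$ over a small box in the variables $(z,h)$. The flows of the $Y_a$ show that $U$ contains one leaf over each point $(z,0)$. Over each open half-box $F$ is a proper submersion, so the remaining leaves form finitely many copies of half-boxes. These are the *pages*. Let $\sigma_i$ be the sign of $h$ on page $i$.

Each arm meets one page of each sign, and each page meets an arm. Adjacent arms share a page, and arms with a common point on $\Lambda$ share both pages. Hence an invariant function $w\in H^1_{\rm loc}(U)$ is locally $H^1$ up to $h=0$ on each page, with a trace $\operatorname{Tr}w$ that is common to all pages.

**Lemma 2.6.** *Let $g$ be smooth near $\bar U$. On each page $|\partial_z^\nu[g]|\le C_{g,\nu}\log(1/|h|)$ for every multi-index $\nu$. If $|g|\le C|\nabla h|$, then $[g]$ extends continuously to $h=0$ on each page, and*

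$$\sum_i\sigma_i[g]_i(z,0)=0.$$

*The weights $\gamma_i(z)=[\,|\nabla h|^2]_i(z,0)$ are positive.*

*Proof.* On the part $|x|\ge|y|$ of a level set in a chart we have $d\ell\asymp d\theta\,dx/|x|$, $|h|^{1/2}\le|x|<1$ and $|\nabla h|\asymp|x|$. The other part is symmetric. This gives the bound for $\nu=0$. The general case follows from $\partial_{z_a}[g]=[Y_ag+g\operatorname{div}_\mu Y_a]$.

If $|g|\le C|\nabla h|$, the region $|\xi|<\delta'$ contributes $O(\delta')$ to $[g]$, uniformly in $(z,h)$. Outside these regions $F$ is a submersion. Hence $[g]_i$ converges uniformly to the integral of $g$ over the set $S_i(z)$ of regular points of the singular leaf that border page $i$. Every regular point borders exactly one page of each sign, and each $S_i(z)$ is open and nonempty. ∎

## 3. The averaged equation

For an open union of leaves $U$, let $V(U)$ be the space of invariant functions in $H^1_{\rm loc}(U)$, and $V_c(U)$ its compactly supported elements. We omit $U$ when $U=M$. By Assumption 2.1(b) and Fubini's theorem,

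$$V=\{w\in H^1_{\rm loc}(M):vw=0\}.\tag{3.1}$$

Define

$$\mathcal E(u,\varphi)=\int\Big(\tfrac12\langle\nabla u,\nabla\varphi\rangle-(bu)\varphi\Big)d\mu,\qquad\mathcal E_\alpha(u,\varphi)=\mathcal E(u,\varphi)+\alpha\int u\varphi\,d\mu .$$

For a bounded measurable $f$, the averaged resolvent equation is

$$u\in V\cap L^\infty,\qquad\mathcal E_\alpha(u,\varphi)=\int f\varphi\,d\mu\quad\text{for all }\varphi\in V_c.\tag{3.2}$$

For each relatively compact $\Omega$, fix $\beta=\beta_\Omega>0$ so large that $\mathcal E_\beta(\varphi,\varphi)\ge C^{-1}\|\varphi\|_{H^1}^2$ whenever $\varphi$ is supported in $\bar\Omega$. Put $q_0=2N/(N-1)$, an admissible Sobolev exponent in every dimension at most $N$.

The next lemma consists of two classical arguments, from [20] and [14, Theorem 8.1]. They test only with truncations, so they apply within $V$.

**Lemma 3.1.** *(i) Let $0\le w\in H^1$ be supported in $\bar\Omega$, and put $w_a=(w-a)^+$. If $\mathcal E_\beta(w,w_a)\le\int gw_a\,d\mu$ for all $a\ge0$, then $\|w\|_\infty\le C_\Omega\|g\|_{L^{2N}(\Omega)}$.*

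*(ii) For $\alpha\ge\alpha_0$, equation (3.2) has at most one solution.*

*Proof.* (i) We have $\mathcal E_\beta(w,w_a)\ge\mathcal E_\beta(w_a,w_a)$. The Sobolev and Hölder inequalities then give, for $a'>a$,

$$(a'-a)\,\mu(w>a')^{1/q_0}\le\|w_a\|_{q_0}\le C\|g\|_{2N}\,\mu(w>a)^{1/2}.$$

Since $q_0>2$, Stampacchia's iteration lemma [20, Lemme 4.1] gives the bound.

(ii) Let $u$ solve (3.2) with $f=0$, and let $\delta>0$. Then $w=(u-\delta\Psi)^+\in V_c$. Suppose that $s=\|w\|_\infty>0$. Since $(\alpha-L)\Psi\ge0$, and $\nabla w=0$ almost everywhere on $\{w=s\}$, testing with $w_a$ for $0<a<s$ gives

$$\|w_a\|_{H^1}\le C\|w_a\|_{L^2(\{a<w<s\})}\le C\mu(a<w<s)^{1/(2N)}\|w_a\|_{H^1}.$$

The measure on the right tends to zero as $a\uparrow s$, a contradiction. So $u\le\delta\Psi$ for every $\delta$, and likewise $-u\le\delta\Psi$. ∎

Near a binding leaf, call $u$ *classical* if it is continuous, smooth on the pages and $C^1$ up to $h=0$ on each page, and if $\bar Lu$ is bounded. The Kirchhoff condition is

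$$\sum_i\gamma_i(z)\,\sigma_i\,\partial_hu_i(z,0)=0.\tag{3.3}$$

**Lemma 3.2.** *Let $U$ be a neighborhood of a binding leaf as in Section 2.3.*

*(i) A classical function $u$ belongs to $V(U)$, and for $\varphi\in V_c(U)$*

$$\mathcal E(u,\varphi)=-\int(\bar Lu)\varphi\,d\mu-\frac12\int\Big(\sum_i\gamma_i\sigma_i\partial_hu_i(z,0)\Big)\operatorname{Tr}\varphi\,dz .$$

*In particular, (3.3) does not depend on the coordinates.*

*(ii) If $u$ solves (3.2) with $f\in\mathcal G$, then $u$ is classical and satisfies (3.3).*

*Proof.* (i) The lift of $u$ is locally Lipschitz. Integrate by parts on $\{|h|>\delta\}$ in each page, using (2.1). The flux through $|h|=\delta$ is

$$J_i=A_i^{hh}\partial_hu_i+\sum_aA_i^{hz_a}\partial_{z_a}u_i .$$

By Lemma 2.6 it is continuous up to $h=0$, so the boundary terms tend to $-\frac12\int\sum_i\sigma_iJ_i(z,0)\operatorname{Tr}\varphi\,dz$. The derivatives $\partial_{z_a}u_i(z,0)$ do not depend on $i$, and $\sum_i\sigma_iA_i^{hz_a}(z,0)=0$. Only the normal derivatives remain.

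(ii) By interior regularity $u$ is smooth on the pages, with $\bar Lu=\alpha u-f$. Appendix A shows that $Y_{a_1}\cdots Y_{a_m}u\in V(U)$ for all $m$. Hence every $\partial_z^\nu u_i$ is locally $H^1$ up to $h=0$. By the Sobolev embedding in $z$, on smaller half-boxes each $\partial_z^\nu u_i$ is continuous up to $h=0$, and $\sup_z|\partial_z^\nu\partial_hu_i|\in L^2(dh)$.

Solving (2.1) for $\partial_hJ_i$ and using Lemma 2.6, we get

$$|\partial_hJ_i|\le C\log\frac1{|h|}\Big(1+\sum_{|\nu|\le1}\sup_z|\partial_z^\nu\partial_hu_i|\Big)\in L^1(dh).$$

So $J_i$ extends continuously to $h=0$. Since $\gamma_i>0$, so does $\partial_hu_i$. The traces of the $u_i$ agree, hence $u$ is classical. Now (i) and (3.2) give (3.3). ∎

A compact set $K\subset\mathcal B$ is *negligible* if there are Lipschitz functions $\eta\in V_c$ of arbitrarily small $H^1$ norm with $0\le\eta\le1$ and $\eta=1$ near $K$. After multiplication by a fixed cutoff, they are supported in any prescribed neighborhood of $K$. By taking maxima over finite subcovers, one sees that a compact subset of a countable union of negligible sets is negligible.

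**Lemma 3.3.** *Under Assumption 2.4, every compact subset of $\mathcal N$ is negligible.*

*Proof.* Let $\Lambda\in\mathcal N$ lie over a stratum $\Sigma$ of codimension $n'\ge1$. Write $\Sigma=\{\psi=0\}$ near $F(\Lambda)$, with $\psi$ a submersion, and regard $\psi$ as a function on a small $U=U_\delta(\Lambda)$. It suffices to show that compact subsets of $U\cap\{\psi=0\}$ are negligible, because countably many such sets cover $\mathcal N$. We claim that for small $\varrho$

$$\int_{U\cap\{|\psi|<\varrho\}}|\nabla\psi|^2\,d\mu\le C\varrho^2\log(1/\varrho).\tag{3.4}$$

Work in one chart $P$ of Lemma 2.3. The image of $\mu|_{P\cap U}$ under $F$ has density at most $C\prod_j\log(1/|h_j|)$. Splitting according to whether $\min_j|h_j|\ge\varrho^{n'+1}$, we find

$$\mu(P\cap U\cap\{|\psi|<\varrho\})\le C\varrho^{n'}\log^k(1/\varrho).$$

This proves (3.4) if $n'\ge3$, or if $n'=2$ and $k\le1$. Since $\Sigma\subset\{h=0,\ e=0\}$, two cases remain.

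If $n'=k=2$, both blocks are real and $\Sigma=\{h=0\}$. Then $|\psi|\asymp|h|$ and $|\nabla\psi|\le C|\xi|$. By (2.3), the integral is at most

$$C\int_{|h|<C\varrho}\Big(\log\frac1{|h_1|}+\log\frac1{|h_2|}\Big)dh\le C\varrho^2\log(1/\varrho).$$

If $n'=1$, the leaf is elliptic. Then $|\psi|\asymp|\zeta|^2$ and $|\nabla\psi|\le C|\zeta|$, so the integral is $O(\varrho^2)$. This proves (3.4).

Let $\eta_i$ be the function of $|\psi|$ that equals $1$ below $2^{-i-1}$, equals $0$ above $2^{-i}$, and is affine in between. By (3.4), $\int_U|\nabla\eta_i|^2d\mu\le Ci$, and these gradients live on disjoint sets. Put

$$\eta=\frac1S\sum_{i=I}^{I'}\frac{\eta_i}{i},\qquad S=\sum_{i=I}^{I'}\frac1i .$$

Then $\eta=1$ near $\{\psi=0\}$ and $\int_U|\nabla\eta|^2d\mu\le C/S$. Taking first $I$ and then $I'$ large makes $\|\eta\|_{H^1(U)}$ as small as we wish. Multiplication by a fixed cutoff from $\mathcal G$ finishes the proof. ∎

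Under Assumption 2.4, let $\mathcal C_K$ be the set of $u\in C_b(\mathcal B_*)$ such that

- $u$ is smooth on $\mathcal B_{\rm reg}$, and $\bar Lu$ extends to a function in $C_b(\mathcal B_*)$;
- near every binding leaf, $u$ is classical and satisfies (3.3).

No gluing condition is imposed on $\mathcal N$.

**Proposition 3.4.** *Every $u\in\mathcal C_K$ solves (3.2) with $f=\alpha u-\bar Lu$.*

*Proof.* By (2.1), Lemma 3.2(i) and a partition of unity, the identity in (3.2) holds for $\varphi\in V_c(\mathcal B\setminus\mathcal N)$.

Let $\chi\in\mathcal G$. By Lemma 3.3 there are functions $\eta_j\to0$ in $H^1$, as in the definition of negligible sets, equal to one near $\mathcal N\cap\operatorname{supp}\chi$. Test with $\chi^2(1-\eta_j)^2u$. Since $u$ and $f$ are bounded, Young's inequality shows that $\chi(1-\eta_j)u$ is bounded in $H^1$. Hence $u\in V$.

If $\varphi\in V_c$ is bounded and supported in $\operatorname{supp}\chi$, then $(1-\eta_j)\varphi\to\varphi$ in $H^1$. So the identity holds for $\varphi$. Truncation removes the boundedness assumption. ∎

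## 4. Continuity at singular leaves

Call $\Lambda$ a *continuity leaf* if the following holds. Whenever $U$ is an open union of leaves containing $\Lambda$, and bounded functions $u\in V(U)$ and $g$ satisfy

$$\mathcal E(u,\varphi)=\int g\varphi\,d\mu\qquad\text{for all }\varphi\in V_c(U),\tag{4.1}$$

we have $\operatorname{osc}_{U_\delta(\Lambda)}u\to0$ as $\delta\to0$.

In that case $u(\Lambda)$ denotes the essential limit of $u$ at $\Lambda$. The function so defined is continuous on the set of continuity leaves. Regular leaves are continuity leaves, by interior regularity for (2.1).

Fix a balanced leaf $\Lambda$, charts $P_1,\dots,P_J$ as in Lemma 2.3, and a small $U=U_\delta(\Lambda)$ covered by them. The numbers $d,k,l$ are the same in all charts. For small $r>0$ put

$$\lambda=\log(1/r),\qquad s=r\lambda^{-1/2},\qquad m=r^{d+2l}s^{n-d-l}\lambda^k .$$

With the target coordinates $(z,h,e)$ of $P_1$, define the smooth invariant function

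$$\rho=\frac{|z|^2+\sum_ie_i}{r^2}+\frac{|h|^2}{s^2}$$

on $U$, and set $U(t)=\{\rho<t^2\}$. By Lemma 2.3(ii), $e_i\ge0$ on $U$. For fixed $t$, the sets $U(t)$ form a base of neighborhoods of $\Lambda$ as $r\to0$.

**Lemma 4.1.** *Fix $q\in(2,q_0)$. There is $K_0\ge1$ such that, for each $t>0$ and all sufficiently small $r$, the following hold with constants independent of $r$:*

$$\mu(U(t))\asymp m;\tag{4.2}$$

$$\int_{U(t)}w\,|\nabla\rho|^2d\mu\le\frac C{r^2}\int_{U(t)}w\,d\mu\qquad\text{for invariant }w\ge0;\tag{4.3}$$

$$\inf_{c\in\mathbb R}\Big(\frac1m\int_{U(t)}|w-c|^qd\mu\Big)^{2/q}\le\frac{Cr^2}m\int_{U(K_0t)}|\nabla w|^2d\mu\qquad\text{for }w\in V(U(K_0t)).\tag{4.4}$$

*Proof. Step 1: one chart.* In a chart $P$ use the rescaled variables $(\hat z,\hat h,\hat\zeta)=(z/r,h/s,\zeta/r)$ of that chart. The Jacobian of this rescaling is $m\lambda^{-k}$. Let $D(t)$ be the Euclidean ball of radius $t$ in these variables, and let $P(t)$ be its preimage in $P$. Write $\hat w_\kappa$ for $w_\kappa$ in the rescaled variables.

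On $D(t)$, for small $r$,

$$\lambda\le\log(1/|h_j|)\le2\lambda\big(1+\big|\log|\hat h_j|\big|\big).$$

Put $W=\prod_j(1+|\log|\hat h_j||)$, which lies in $L^p(D(t))$ for all $p<\infty$. By (2.3), every invariant $w\ge0$ satisfies

$$C^{-1}\int_{D(t)}\hat w_\kappa\le\frac1m\int_{P(t)\cap P_\kappa}w\,d\mu\le C\int_{D(t)}\hat w_\kappa W\tag{4.5}$$

and

$$\int_{P(t)}w\,|\xi|^2d\mu\le\frac C\lambda\int_{P(t)}w\,d\mu.\tag{4.6}$$

On $P_\kappa$ we have $|\partial_{y_j}w|=|x_j|\,|\partial_{h_j}w_\kappa|$. After integration in $x$, the energy therefore controls $|\partial_zw_\kappa|^2+|\partial_\zeta w_\kappa|^2$ with weight $\lambda^k$, and $|\partial_hw_\kappa|^2$ with weight $\lambda^{k-1}$. Since $s^2\lambda=r^2$, this gives

$$\int_{D(t)}|\nabla\hat w_\kappa|^2\le\frac{Cr^2}m\int_{P(t)}|\nabla w|^2d\mu.\tag{4.7}$$

*Step 2: comparison of the charts.* Let $(z,h,e)$ and $(z',h',e')$ be the target coordinates of two charts. By Lemma 2.3(ii), $|e|\le C|e'|$. In each chart $\operatorname{Im}dF$ at the center is the $z$-space. Since $\Lambda$ is balanced, it follows that $\partial h/\partial z'=0$ at the origin. Thus

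$$|z|\le C(|z'|+|h'|+|e'|),\qquad|h|\le C(|h'|+|e'|+|z'|^2).$$

We have $r^2=o(s)$ and $s\le r$. Also $P_j(t)$ is connected, and so lies in $U$ for small $r$. Hence there is $K\ge1$, independent of $t$, such that for small $r$

$$P_j(t/K)\subset U(t)\cap P_j\subset P_j(Kt).\tag{4.8}$$

Together with (4.5), this proves (4.2).

*Step 3: the gradient of $\rho$.* The function $\sum_ie_i$ is smooth and nonnegative near $\Lambda$, so $|\nabla\sum_ie_i|^2\le C\sum_ie_i$. Hence $|\nabla\rho|\le C(r^{-1}+s^{-1}|\nabla h|)$ on $U(t)$.

Denote the coordinates of $P_j$ by primes. On $U(t)\cap P_j$ we have $|\partial h/\partial z'|\le Cr$, $|\nabla e'|\le Cr$ and $|\nabla h'|\le C|\xi'|$. So $|\nabla h|\le C(r+|\xi'|)$, and

$$|\nabla\rho|^2\le Cr^{-2}(1+\lambda|\xi'|^2).$$

Now (4.3) follows from (4.8) and from (4.6) applied to $w\mathbf 1_{U(t)}$.

*Step 4: chaining.* Put $K_0=K^2$ and

$$E^2=\frac{r^2}{m}\int_{U(K_0t)}|\nabla w|^2d\mu .$$

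For every arm $\kappa$ of every chart, let $c_\kappa$ be the mean of $\hat w_\kappa$ over $D(Kt)$. By (4.7), (4.8) and the Euclidean Sobolev–Poincaré inequality,

$$\|\hat w_\kappa-c_\kappa\|_{L^{q_0}(D(Kt))}\le CE.\tag{4.9}$$

For adjacent arms the functions agree on half of the ball, so $|c_\kappa-c_{\kappa'}|\le CE$.

Next let $\kappa,\kappa'$ be arms of different charts with a common point on $\Lambda$. Fix a neighborhood $G$ of that point which is relatively compact in both arms. On $G$ the variables $x_j$ of both arms are bounded away from zero. Hence $\mu(G\cap U(t))\ge C^{-1}m\lambda^{-k}$ by (4.8), while (4.9) gives

$$\int_{G\cap U(t)}\big(|w-c_\kappa|+|w-c_{\kappa'}|\big)d\mu\le Cm\lambda^{-k}E .$$

Again $|c_\kappa-c_{\kappa'}|\le CE$.

By Lemma 2.3(i), (4.9) therefore holds with one constant $c$ in place of all the $c_\kappa$. The upper bound in (4.5) and Hölder's inequality give (4.4). ∎

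**Proposition 4.2.** *Every leaf in $\mathcal B_*$ is a continuity leaf.*

*Proof.* Let $u$ and $g$ be as in (4.1).

*Balanced leaves.* We use Moser's logarithmic argument [19]. Let $\omega=\operatorname{osc}_{U(4K_0)}u$. We show that there is $\delta\in(0,1)$ such that, for all small $r$,

$$\operatorname{osc}_{U(1)}u\le(1-\delta)\omega\qquad\text{or}\qquad\delta\omega\le r^2\|g\|_\infty.\tag{4.10}$$

As $r\to0$, both oscillations in (4.10) tend to the same finite limit. By (4.10) that limit is zero.

Suppose that the second alternative fails, with $\delta$ to be chosen. Replacing $u$ by $\pm u$ plus a constant, we may assume that $0\le u\le\omega$ on $U(4K_0)$ and that $u\ge\omega/2$ on at least half of $U(1)$. Put

$$\tilde u=u/\omega+\delta,\qquad\Phi=-\log(2\tilde u),\qquad w=1+\Phi^+ .$$

Test (4.1) with $\psi/\tilde u$, where $\psi\in V_c(U(4K_0))$ is bounded and nonnegative. Since $|g|/(\omega\tilde u)\le r^{-2}$ and $2|b\Phi|\le\frac12|\nabla\Phi|^2+C$, we get

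$$\int\Big(\langle\nabla\Phi,\nabla\psi\rangle+\tfrac12|\nabla\Phi|^2\psi\Big)d\mu\le\frac C{r^2}\int\psi\,d\mu,\tag{4.11}$$

with $C$ independent of $\delta$ and $r$.

Take $\psi=\eta^2$, where $\eta$ is a fixed Lipschitz function of $\rho$, equal to one on $U(2K_0)$ and to zero outside $U(3K_0)$. By (4.2) and (4.3),

$$\int_{U(2K_0)}|\nabla\Phi|^2d\mu\le Cmr^{-2}.$$

Since $w=1$ on half of $U(1)$, (4.2) and (4.4) give $m^{-1}\int_{U(2)}w^2d\mu\le C$. The iteration in Appendix B improves this to $w\le C_0$ on $U(1)$, with $C_0$ independent of $\delta$ and $r$.

Choose $\delta=e^{-C_0}/4$. Then $\tilde u\ge2\delta$, that is $u\ge\delta\omega$, on $U(1)$. This proves (4.10).

*Two degrees of freedom.* Let $n=2$ and let $\Lambda$ be nondegenerate. Suppose first that $l\ge1$. If some closed orbit has $k=0$, it is open in $\Lambda$ and so equals $\Lambda$. Otherwise all closed orbits have $d=0$ and $k=1$. In both cases $\Lambda$ is balanced.

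Now let $l=0$ and $F(\Lambda)=0$. We use the Courant–Lebesgue argument. Take $U$ small and covered by the charts of Lemma 2.3. Each $u_\kappa$, as a function of the value of $F$, is in $H^1$ on a small disc in $\mathbb R^2$.

For adjacent arms these functions agree at least on one side of a smooth curve through $0$. For arms with a common point on $\Lambda$ they agree near $0$. So for almost every small $\varrho$, the $u_\kappa$ are continuous on the circle $C_\varrho$ of radius $\varrho$, and the union of their ranges there is an interval $I_\varrho$. Its length satisfies

$$|I_\varrho|^2\le C\varrho\sum_\kappa\int_{C_\varrho}|\nabla u_\kappa|^2,\qquad\text{so}\qquad\int_0|I_\varrho|^2\,\frac{d\varrho}\varrho<\infty .$$

By Sard's theorem and Fubini's theorem, almost every $\varrho$ is also a regular value of $|F|$ for which the trace of $u$ on $U\cap\{|F|=\varrho\}$ takes its values in $I_\varrho$. Choose such radii $\varrho\to0$ with $|I_\varrho|\to0$, and put $U'=U\cap\{|F|<\varrho\}$.

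The function $w=(u-\max I_\varrho)^+\mathbf 1_{U'}$ belongs to $V_c(U)$. By (4.1) it satisfies the hypothesis of Lemma 3.1(i) with right-hand side $C\mathbf 1_{U'}$. Hence $\|w\|_\infty\le C\mu(U')^{1/(2N)}\to0$. The same holds for $-u$, so $\operatorname{osc}_{U'}u\to0$. ∎

## 5. Tightness and uniform estimates

This section uses only Assumption 2.1. The fast field drops out of all its estimates, because

$$\int(vw)\,\varphi\,d\mu=0\quad\text{for }w\in H^1_{\rm loc},\ \varphi\in V_c .\tag{5.1}$$

Taking $\varphi=1$ on the support of $w$, we get in particular $\int(vw)\,\vartheta(w)\,d\mu=0$ for bounded, compactly supported $w\in H^1$ and continuous $\vartheta$.

Let $\Omega=\{\Psi<R\}$, where $R$ is a regular value of $\Psi$, and let $\tau_\Omega$ be the exit time from $\Omega$. For compact $M$ we take $\Omega=M$.

**Lemma 5.1.** *The processes $X^\varepsilon$ do not explode. The laws of $Z^\varepsilon$, for all $\varepsilon>0$ and all starting points in a compact set, are tight in $C([0,\infty),\mathcal B)$.*

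*Proof.* Since $L_\varepsilon\Psi=L\Psi\le\alpha_0\Psi$, we have $\mathbb P_x(\tau_\Omega\le T)\le e^{\alpha_0T}\Psi(x)/R$. This gives nonexplosion and compact containment.

Since $vF=0$, the drift and diffusion coefficients of $F(X^\varepsilon_{t\wedge\tau_\Omega})$ are bounded uniformly in $\varepsilon$. Kolmogorov's criterion controls its modulus of continuity. The image of a time interval under $X^\varepsilon$ is connected, so Lemma 2.2 transfers this control to $Z^\varepsilon$. ∎

**Lemma 5.2.** *For every $T$, every $x\in\Omega$ and every Borel $f\ge0$,*

$$\mathbb E_x\int_0^{T\wedge\tau_\Omega}f(X_t^\varepsilon)\,dt\le C_{\Omega,T}\|f\|_{L^{2N}(\Omega)}.$$

*Consequently every limit point of $Z^\varepsilon$ lies in $\mathcal B_{\rm reg}$ for almost every time, almost surely.*

*Proof.* By density it suffices to treat smooth $f\ge0$. Let $w\ge0$ solve $(\beta-L_\varepsilon)w=f$ in $\Omega$ with zero boundary values. By (5.1), $\mathcal E_\beta(w,w_a)=\int fw_a\,d\mu$ for all $a\ge0$. Lemma 3.1(i) then bounds

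$$w(x)=\mathbb E_x\int_0^{\tau_\Omega}e^{-\beta t}f(X_t^\varepsilon)\,dt .$$

For continuous invariant $f$ the bound passes to limit points by lower semicontinuity. Their expected occupation measures are therefore absolutely continuous with respect to $\pi_*\mu$. ∎

**Lemma 5.3.** *Let $K$ be negligible. Almost surely, a limit point of $Z^\varepsilon$ does not visit $K$ at any positive time.*

*Proof.* Take $\Omega$ containing $K$ and the starting points. Let $\eta$ be as in the definition of negligible sets, supported in $\Omega$. Choose an open set $O\subset M$ with smooth boundary such that $K\subset O$ and $\eta=1$ near $\bar O$. Let $\sigma$ be the hitting time of $\bar O$, and put

$$w(x)=\mathbb E_x[e^{-\beta\sigma};\ \sigma<\tau_\Omega].$$

Then $(\beta-L_\varepsilon)w=0$ in $\Omega\setminus\bar O$, and $w-\eta\in H_0^1(\Omega\setminus\bar O)$. Testing with $w-\eta$ and using (5.1) gives $\mathcal E_\beta(w,w)=\mathcal E_\beta(w,\eta)$. Hence $\|w\|_{H^1}\le C\|\eta\|_{H^1}$. Since $0\le w\le1$, we get $\|w\|_{2N}\le C\|\eta\|_{H^1}^{1/N}$.

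Let $O'\subset O$ be an open union of leaves containing $K$, and let $0<t_0<T$. Let $A$ be the open set of paths in $\mathcal B$ that stay in $\Omega$ during $[0,T]$ and meet $O'$ during $[t_0,T]$. Apply the Markov property at each $t\le t_0$ and average over $t$. By Lemma 5.2,

$$\mathbb P_x(Z^\varepsilon\in A)\le\frac{e^{\beta T}}{t_0}\,\mathbb E_x\int_0^{t_0\wedge\tau_\Omega}w(X_t^\varepsilon)\,dt\le C\|\eta\|_{H^1}^{1/N}.$$

By the portmanteau theorem the same bound holds for limit points. Let $\|\eta\|_{H^1}\to0$, and then let $t_0\to0$ and $R,T\to\infty$. ∎

## 6. Convergence of the slow motion

For bounded Borel $f$ on $M$, let $R_\alpha^\varepsilon f(x)=\mathbb E_x\int_0^\infty e^{-\alpha t}f(X_t^\varepsilon)\,dt$. The first half of the next proof is the variational argument of [3, 4]. The second half upgrades it to single starting points.

**Proposition 6.1.** *Let $\alpha\ge\alpha_0$, and let $f^\varepsilon$ be uniformly bounded Borel functions converging to $f$ in $L^1_{\rm loc}$. Then (3.2) has a unique solution $R_\alpha f$, and $R^\varepsilon_\alpha f^\varepsilon\to R_\alpha f$ in $L^1_{\rm loc}$. If $\Lambda$ is a continuity leaf and $\pi(x_\varepsilon)\to\Lambda$, then*

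$$R_\alpha^\varepsilon f^\varepsilon(x_\varepsilon)\longrightarrow R_\alpha f(\Lambda).$$

*Proof.* The functions $u^\varepsilon=R_\alpha^\varepsilon f^\varepsilon$ are uniformly bounded. By elliptic regularity they are continuous, belong to $H^2_{\rm loc}$, and solve $(\alpha-L_\varepsilon)u^\varepsilon=f^\varepsilon$.

Test this equation with $\chi^2u^\varepsilon$, where $\chi\in\mathcal G$. The fast term vanishes by (5.1), so $u^\varepsilon$ is bounded in $H^1_{\rm loc}$. Let $u$ be a weak limit point. Multiplying the equation by $\varepsilon$ gives $vu=0$, so $u\in V$ by (3.1). Testing with $\varphi\in V_c$ and using (5.1) shows that $u$ solves (3.2). By Lemma 3.1(ii) and Rellich's theorem, $u^\varepsilon\to u$ in $L^p_{\rm loc}$ for every $p<\infty$.

Let $U=U_\delta(\Lambda)$ and $t>0$. The Markov property gives $|u^\varepsilon(x)-\mathbb E_xu^\varepsilon(X^\varepsilon_s)|\le Cs$. Average this over $s\le t$ and apply Lemma 5.2:

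$$|u^\varepsilon(x_\varepsilon)-u(\Lambda)|\le Ct+C\,\mathbb P_{x_\varepsilon}(\tau_U\le t)+\operatorname{osc}_Uu+\frac Ct\|u^\varepsilon-u\|_{L^{2N}(U)}.$$

Let $\varepsilon\to0$, then $t\to0$, then $\delta\to0$. The probability vanishes in the limit by Lemma 5.1, and the oscillation vanishes because $\Lambda$ is a continuity leaf. ∎

Our first limit theorem makes no assumption on the singularities and does not use a symplectic structure.

**Theorem 6.2.** *Suppose that Assumption 2.1 holds. Let $\Lambda$ be a continuity leaf, for instance a regular leaf, and let $X^\varepsilon$ start at points $x_\varepsilon$ with $\pi(x_\varepsilon)\to\Lambda$. Then $Z^\varepsilon$ converges in law in $C([0,\infty),\mathcal B)$. The limit law $\mathbb P_\Lambda$ depends only on $\Lambda$, and is determined by*

$$\mathbb E_\Lambda\int_{(0,\infty)^j}\prod_{i=1}^je^{-\alpha_it_i}f_i(Z_{t_1+\dots+t_i})\,dt=R_{\alpha_1}\big(f_1R_{\alpha_2}(f_2\cdots R_{\alpha_j}f_j)\big)(\Lambda)\tag{6.1}$$

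*for $j\ge1$, $f_i\in C_b(\mathcal B)$ and $\alpha_i\ge\alpha_0$.*

*Proof.* The laws are tight by Lemma 5.1. By the Markov property, $Z^\varepsilon$ satisfies (6.1) with $R^\varepsilon$ in place of $R$ and $x_\varepsilon$ in place of $\Lambda$. The right-hand sides converge by $j$ applications of Proposition 6.1. The left-hand side is the expectation of a bounded continuous functional of the path. So every limit point satisfies (6.1). By uniqueness of Laplace transforms and continuity of paths, (6.1) determines the finite-dimensional distributions. ∎

We can now prove the main theorem. A solution of the martingale problem for $(\bar L,\mathcal C_K)$ is a càdlàg process $Z$ in $\mathcal B_*$ such that

$$u(Z_t)-\int_0^t\bar Lu(Z_s)\,ds$$

is a martingale for every $u\in\mathcal C_K$.

**Theorem 6.3.** *Suppose that Assumptions 2.1 and 2.4 hold. The latter holds for every real-analytic completely integrable system with nondegenerate singularities. Let $\Lambda\in\mathcal B_*$.*

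*(i) The martingale problem for $(\bar L,\mathcal C_K)$ started at $\Lambda$ has exactly one solution $Z$ in law. It has continuous paths and the strong Markov property, and its law depends continuously on $\Lambda$.*

*(ii) Almost surely, $Z_t\in\mathcal B_{\rm reg}\cup\Gamma$ for all $t>0$.*

*(iii) If $\pi(x_\varepsilon)\to\Lambda$ and $X^\varepsilon$ starts at $x_\varepsilon$, then $Z^\varepsilon\Rightarrow Z$ in $C([0,\infty),\mathcal B)$.*

*The set $\mathcal B_*$ contains every leaf that is not a corner. It equals $\mathcal B$ if $n\le2$, or if every singular leaf satisfies the non-splitting condition.*

*Proof.* The statements about analytic systems and about $\mathcal B_*$ were proved in Section 2.

By Proposition 4.2 and Theorem 6.2, $Z^\varepsilon$ converges to a continuous process $Z$ with law $\mathbb P_\Lambda$. This holds for every sequence $x_\varepsilon$ with $\pi(x_\varepsilon)\to\Lambda$, so a diagonal argument shows that $\mathbb P_\Lambda$ is weakly continuous in $\Lambda\in\mathcal B_*$. By Lemmas 3.3 and 5.3, $Z$ satisfies (ii). In particular it stays in $\mathcal B_*$.

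*The limit solves the martingale problem.* Let $u\in\mathcal C_K$ and $\alpha\ge\alpha_0$. Put $f=\alpha u-\bar Lu$ on $\mathcal B_{\rm reg}$ and $f=0$ elsewhere. By Proposition 3.4 and continuity, $u=R_\alpha f$ on $\mathcal B_*$.

We use $u^\varepsilon=R_\alpha^\varepsilon f$ as the corrected test function. The process

$$e^{-\alpha t}u^\varepsilon(X_t^\varepsilon)+\int_0^te^{-\alpha s}f(Z_s^\varepsilon)\,ds$$

is a martingale, bounded uniformly in $\varepsilon$. By Proposition 6.1, if $\Lambda_\varepsilon\to\Lambda'\in\mathcal B_*$, then both the maximum and the minimum of $u^\varepsilon$ on $\Lambda_\varepsilon$ tend to $u(\Lambda')$. Moreover $f$ is continuous on the open set $\mathcal B_{\rm reg}$, where $Z$ lies at almost every time by Lemma 5.2.

Multiply an increment of the martingale by a bounded continuous functional of the earlier path of $Z^\varepsilon$, and take expectations. Skorokhod's representation and dominated convergence let us pass to the limit. Thus

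$$e^{-\alpha t}u(Z_t)+\int_0^te^{-\alpha s}(\alpha u-\bar Lu)(Z_s)\,ds$$

is a martingale. Integration by parts in time gives the required martingale property.

*Uniqueness.* Let $f\in\mathcal G$, $\alpha\ge\alpha_0$ and $u=R_\alpha f$. By Proposition 4.2, $u\in C_b(\mathcal B_*)$. It is smooth on $\mathcal B_{\rm reg}$, where $\bar Lu=\alpha u-f$. By Lemma 3.2(ii), $u\in\mathcal C_K$. Hence every solution $Z'$, with any initial law, satisfies

$$\int_0^\infty e^{-\alpha t}\,\mathbb Ef(Z'_t)\,dt=\mathbb E\,u(Z'_0).$$

Since $\mathcal G$ is dense in $C_0(\mathcal B)$ and the paths are right-continuous, the initial law determines all one-dimensional distributions. On a separable metric space, and for test functions in $C_b$, this implies uniqueness in law and the strong Markov property [6, Chapter 4, Theorem 4.2 and Corollary 4.3]. ∎

**Remark 6.4 (Coupled oscillators).** Let $M=\mathbb R^{2n}$ and $F=(H_1(x_1),\dots,H_n(x_n))$, where the $H_j$ are smooth proper Morse functions on the plane. Assumption 2.4 holds by the Morse lemma, with the product stratification, and all leaves are balanced. Under Assumption 2.1, Theorem 6.3 therefore applies from every starting point. The noises acting on different oscillators may be correlated, and may depend on the whole state.

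**Remark 6.5 (Universality of the gluing condition).** The weights $\gamma_i$ depend only on the second-order part of $L$ along the separatrix. Neither the drift $b$ nor the mixed coefficients $A^{hz_a}$ produce a term at the binding. The limit is also the same for all fields $v$ that satisfy Assumption 2.1 with the given $F$ and $\mu$.

## Appendix A. Tangential regularity in the proof of Lemma 3.2

Marconi [18, Section 3] obtains regularity at a smooth binding from tangential difference quotients that preserve the common trace. We take the quotients on $M$ instead, along the fields $Y_a$, so that the singular coefficients in (2.1) never appear.

By a *form* we mean the integral of a bilinear expression in $(w,\nabla w)$ and $(\varphi,\nabla\varphi)$ with smooth coefficients. We prove by induction on $m$ that $w_0=Y_{a_1}\cdots Y_{a_m}u$ belongs to $V(U)$ and satisfies

$$\sum_{i\ge0}\mathcal A_i(w_i,\varphi)=\int\tilde f\varphi\,d\mu\qquad\text{for all }\varphi\in V_c(U).\tag{A.1}$$

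Here the sum is finite, the $\mathcal A_i$ are forms, $\mathcal A_0=\mathcal E_\alpha$, and $\tilde f$ is smooth. For $i\ge1$, $w_i$ is a $Y$-derivative of $u$ of order less than $m$. The case $m=0$ is (3.2).

Assume the claim up to order $m$. Let $\phi_t$ be the flow of $Y_a$, and put $D_tw=(w\circ\phi_t-w)/t$. Since $\phi_t$ maps leaves to leaves, it preserves invariant functions. Insert $\varphi\circ\phi_{-t}$ in (A.1) and change variables:

$$\sum_i\mathcal A_i^t(w_i\circ\phi_t,\varphi)=\int\tilde f_t\,\varphi\,d\mu,$$

where $\mathcal A_i^t$ and $\tilde f_t$ depend smoothly on $t$. Subtracting (A.1) and dividing by $t$ gives

$$\mathcal E_\alpha(D_tw_0,\varphi)=-\sum_{i\ge1}\mathcal A_i(D_tw_i,\varphi)-\sum_{i\ge0}\frac{\mathcal A_i^t-\mathcal A_i}t(w_i\circ\phi_t,\varphi)+\int\frac{\tilde f_t-\tilde f}t\,\varphi\,d\mu .$$

For $i\ge1$, the quotients $D_tw_i$ are bounded in $H^1_{\rm loc}$, because $Y_aw_i\in V(U)$. So for $\varphi$ supported in a fixed compact set, the right-hand side is at most $C\|\varphi\|_{H^1}$, uniformly for small $t$.

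The quotients $D_tw_0$ are bounded in $L^2_{\rm loc}$. Testing with $\chi^2D_tw_0$, where $\chi\in\mathcal G$ is supported in $U$, shows that they are bounded in $H^1_{\rm loc}$. Letting $t\to0$, we obtain $Y_aw_0\in V(U)$ and an identity of the form (A.1) for it. This completes the induction.

## Appendix B. The iteration in the proof of Proposition 4.2

All norms and integrals here are taken with respect to $\mu/m$. By (4.2) and (4.4), every $\varphi\in V_c(U)$ vanishing outside $U(2)$ satisfies

$$\|\varphi\|_q^2\le C\big(r^2\|\nabla\varphi\|_2^2+\|\varphi\|_2^2\big).\tag{B.1}$$

Let $p\ge2$ and $1\le t<t'\le2$. Let $\eta$ be the piecewise affine function of $\rho$ equal to one on $U(t)$ and to zero outside $U(t')$. Then $|\nabla\eta|\le|\nabla\rho|/(t'-t)$.

Take $\psi=\eta^2w^{p-1}$ in (4.11); this is allowed because $w$ is bounded. We have $\langle\nabla\Phi,\nabla w\rangle=|\nabla w|^2$, and the term containing $\nabla\eta$ is controlled by Young's inequality against $\frac12|\nabla\Phi|^2\psi$. Thus

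$$(p-1)\int\eta^2w^{p-2}|\nabla w|^2\le\int w^{p-1}\big(2|\nabla\eta|^2+Cr^{-2}\eta^2\big).$$

Since $w\ge1$ is invariant, (4.3) gives

$$r^2\|\nabla(\eta w^{p/2})\|_2^2\le\frac{Cp}{(t'-t)^2}\int_{U(t')}w^p .$$

By (B.1),

$$\|w\|_{L^{pq/2}(U(t))}\le\Big(\frac{Cp}{(t'-t)^2}\Big)^{1/p}\|w\|_{L^p(U(t'))}.$$

Iterate with the exponents $p_i=2(q/2)^i$ and the radii $t_i=1+2^{-i}$. The product of the constants converges, so $\|w\|_{L^\infty(U(1))}\le C\|w\|_{L^2(U(2))}$, with $C$ independent of $r$ and $\delta$.
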